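\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbA}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Bridging loops and annulus moduli for non-simple CLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $\kappa\in(4,8)$, Ang, Sun, Yu and Zhuang found the probability that the CLE$_\kappa$ loop around a point touches the boundary, jointly with its conformal radius. We extend this to the joint law of four quantities: the touching event, the conformal radius, the modulus of the annulus between the loop and the boundary, and the number of other loops that bridge this annulus. For $\kappa=6$ the law of this number is given by Catalan numbers. We also find the law of the modulus for every loop in the nested sequence, answering a question of Gwynne, Miller and Qian. This establishes, for CLE, Cardy's annulus partition function in the dense phase and five of the seven parameters in its refinement by Dubail, Jacobsen and Saleur. The main new tool is a description of the bridging loops as a renewal process in the half-plane, closed up into an annulus by Koenigs linearization.
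\end{abstract}

\section{Introduction}

The conformal loop ensemble CLE$_\kappa$~\cite{She09} is the continuum model for the loops of the critical $O(n)$ and Fortuin--Kasteleyn models. When $\kappa\in(4,8)$, its loops touch each other and the boundary. Ang, Sun, Yu and Zhuang~\cite{ASYZ} computed the probability that the loop around a given point touches the boundary. They also split the law of its conformal radius, due to Schramm, Sheffield and Wilson~\cite{SSW}, according to this event.

If the loop does not reach the boundary, two further questions arise. How far away does it stay, and how many other loops join it to the boundary? We answer both, jointly with the conformal radius and for all $\kappa\in(4,8)$. The formulas of~\cite{ASYZ} are marginals of ours, and they are also an input to the proof.

Sections~\ref{sec:bridge} and~\ref{sec:annulus} contain the statements, and Sections~\ref{sec:overview} and~\ref{sec:outlook} discuss the method and what remains open. After the preliminaries in Section~\ref{sec:pre}, we treat the modulus in Section~\ref{sec:mod} and the bridging loops in Section~\ref{sec:renewal}. Section~\ref{sec:final} derives the formulas.

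\subsection{The number of bridging loops}\label{sec:bridge}

Throughout, $\kappa\in(4,8)$ and
\[
\beta=\frac4\kappa,\qquad \theta=1-\beta,\qquad n=2\cos\pi\theta,\qquad
x=x(\lambda)=\frac\pi4\sqrt{(\kappa-4)^2-8\kappa\lambda},\qquad x_0=x(0)=\frac{\pi\theta}\beta .
\]
Take a nested CLE$_\kappa$ in the unit disk $\D$. Let $\cL=\cL_1,\cL_2,\dots$ be the loops that surround $0$, meaning that they have nonzero winding number, listed from the outside in. Let $D_k$ be the component of $\D\setminus\cL_k$ containing $0$, and let $\CR_k$ be its conformal radius seen from $0$. Put $T=\{\cL\cap\partial\D\ne\emptyset\}$ and
\[
A=\frac{n\sin\theta x}{\sin x},\qquad B=\frac{\sin(1-2\theta)x}{\sin x},\qquad S=\frac{n}{2\cos\beta x}.
\]
By \cite{SSW} and \cite[Theorem 1.2]{ASYZ}, for $\lambda>\lambda_0:=\frac{3\kappa}{32}+\frac2\kappa-1$,
\begin{equation}\label{eq:known}
\E[\CR_1^\lambda]=S,\qquad \E[\CR_1^\lambda;T]=A,\qquad \E[\CR_1^\lambda;T^c]=BS.
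\end{equation}
The formula for $T$ holds for all $\lambda>\frac\kappa8-1$.

On $T^c$, let $J$ be the number of loops that touch both $\partial\D$ and $\cL$. We call them \emph{bridging loops}. For $u\in[0,1]$, define $\delta=\delta(u)\in(0,1]$ by
\begin{equation}\label{eq:delta}
\cos\pi\delta=u\cos\pi\theta+(1-u)\cos3\pi\theta .
\end{equation}

\begin{theorem}\label{thm:J}
For $u\in[0,1]$ and $\lambda>\frac\kappa8-1$,
\begin{equation}\label{eq:J}
\E[\CR_1^\lambda\,u^J;\,T^c,\,J\ge1]=\frac n2\cdot\frac{\cos(1-3\theta)x-\cos(1-\delta)x}{\sin^2x}.
\end{equation}
For $\lambda>\lambda_0$ we have $\E[\CR_1^\lambda;T^c,J=0]=B^2S$.
\end{theorem}

At $u=1$ the two expressions add up to $BS$. The case $u=1$ and the formula for $J=0$ follow quickly from~\cite{ASYZ}; the content of the theorem is the dependence on $u$. For $\kappa=6$ and $\lambda=0$, the right side of~\eqref{eq:J} is $\frac12(1-\sqrt{1-3u/4})$. So for CLE$_6$,
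\[
\bbP[T]=\frac12,\qquad \bbP[T^c,J=0]=\frac14,\qquad
\bbP[T^c,J=j]=\frac1j\binom{2j-2}{j-1}\Big(\frac3{16}\Big)^j\quad(j\ge1).
\]

\subsection{The modulus and the annulus partition function}\label{sec:annulus}

When $\cL_k\cap\partial\D=\emptyset$, let $\cA_k$ be the doubly connected component of $\D\setminus\cL_k$. This is the event $T^c$ for $k=1$, and it has probability one for $k\ge2$ \cite[Theorem 1.2]{GMQ}. Let $\tau_k$ be the modulus of $\cA_k$, so that $\cA_k$ is conformally equivalent to $\bbA_{\tau_k}$, where $\bbA_\tau=\{e^{-2\pi\tau}<|z|<1\}$. The \emph{annulus ensemble} is $\cA_k$ together with the loops in its closure, up to conformal maps that preserve the outer boundary.

Gwynne, Miller and Qian~\cite{GMQ} defined CLE$_\kappa$ on $\bbA_\tau$ with $k-1$ non-contractible loops as the annulus ensemble conditioned on $\tau_k=\tau$. After their Theorem~1.2 they ask for the law of the modulus.

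\begin{theorem}\label{thm:indep}
Fix $k\ge1$ and condition on $\cL_k\cap\partial\D=\emptyset$. Then $e^{2\pi\tau_k}\CR_k$ is independent of the annulus ensemble, and in particular of $\tau_k$. For $\lambda>\frac\kappa8-1$ its moment of order $\lambda$ is
\[
r(\lambda)=\frac{x}{\sin x}\cdot\frac{\sin x_0}{x_0}.
\]
\end{theorem}

Write $\Phi(\lambda,u)$ for the sum of the two expressions in Theorem~\ref{thm:J}. Together the two theorems give the full joint law:
\[
\E[\CR_1^\lambda\,e^{-2\pi\mu\tau_1}u^J;T^c]=\frac{r(\lambda)}{r(\lambda+\mu)}\,\Phi(\lambda+\mu,u),\qquad\lambda,\mu\ge0 .
\]
The densities are explicit as well. For $\tau>0$ set
\[
q=e^{-\pi/\tau},\qquad \br{\xi}=q^{\xi^2/(4\beta)},\qquad
w(\tau)=\frac{\theta\cos\pi\theta}{\sqrt{\beta\tau}\,\sin x_0}\,e^{\pi\theta^2\tau/\beta}.
\]
Let $T_1=T$, and for $k\ge2$ let $T_k$ be the event that $\cL_k$ touches $\cL_{k-1}$.

\begin{theorem}\label{thm:annulus}
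\begin{enumerate}
\item[(1)] For $\chi\in(0,\pi/2]$,
\[
\sum_{k\ge1}\Big(\frac{2\cos\chi}{n}\Big)^{k-1}\bbP[\tau_k\in d\tau]
=w(\tau)\sum_{m\in\Z}\frac{\sin(m+1)\chi}{\sin\chi}\,\br{\beta m-\theta}\,d\tau .
\]
\item[(2)] For $u\in[0,1]$ we have $\E[u^J;J\ge1,\tau_1\in d\tau]=w(\tau)Z_u(\tau)\,d\tau$, where
\[
Z_u(\tau)=\sum_{m\in\Z}\big(\br{\delta(u)+2m}-\br{3\theta+2m}\big).
\]
\item[(3)] Let $k\ge2$ and $i,i'\in\{0,1\}$. Put $\Phi_1=A$ and $\Phi_0=BS$, evaluate at $x=\sqrt{-1}\,y$, and expand
$\frac2n\sinh y\;\Phi_i\Phi_{i'}S^{k-2}=\sum_{\xi>0}c_\xi e^{-\xi y}$. Then
\[
\bbP[1_{T_1}=i,\,1_{T_k}=i',\,\tau_k\in d\tau]=w(\tau)\sum_\xi c_\xi\br\xi\,d\tau .
\]
\end{enumerate}
\end{theorem}

Up to a factor that depends only on $\tau$, the series in (1) is the $O(n)$ partition function predicted by Saleur and Bauer~\cite{SB} and Cardy~\cite{Car06}. Dubail, Jacobsen and Saleur~\cite{DJS} proposed a refinement in which the weight of a loop depends on its homotopy class and on the boundaries it touches. To compare with it, let $\ell=2\cos\chi$ with $\chi\in(0,\pi)$, and let $\ell_i=\sin(v_i+\chi)/\sin v_i$ for $i=1,2$. Define $W_1=u^J$ on $T^c$. For odd $k\ge3$, let $W_k$ be the product of one factor for each of $\cL_1,\dots,\cL_{k-1}$. The factor is $\ell_1/n$ for $\cL_1$ on $T_1$, it is $\ell_2/n$ for $\cL_{k-1}$ on $T_k$, and it is $\ell/n$ in every other case.

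\begin{corollary}\label{cor:DJS}
The measure $\sum_{k\ \mathrm{odd}}\E[W_k;\tau_k\in d\tau]$ has density $w(\tau)$ times
\[
\sum_{m\in\Z}\br{\delta+2m}+\sum_{\epsilon_1,\epsilon_2=\pm1}\ \sum_{j\ge1,\,m\ge0}
\frac{\sin(\epsilon_1v_1+\epsilon_2v_2+(2j-1)\chi)\sin\chi}{\epsilon_1\epsilon_2\sin v_1\sin v_2}\,
\br{2\beta j+2m-\theta(\epsilon_1+\epsilon_2-1)} .
\]
\end{corollary}

After division by $q^{1/24}\prod_{m\ge1}(1-q^m)$, this is the main formula of~\cite{DJS} with $r_1=r_2=1$ and $r_{12}=\delta/\theta$.

For simple CLE, the analogues of Theorems~\ref{thm:indep} and~\ref{thm:annulus}(1) are due to Aru, Lupu and Sep\'ulveda~\cite{ALS} for $\kappa=4$, $k=1$, and to Ang, Remy and Sun~\cite{ARS22} in general. For $\kappa=6$, Sun, Xu and Zhuang~\cite{SXZ} derived the probabilities of one-arm and two-arm crossings of an annulus, and they announced plans to treat other models. Miller and Werner~\cite{MW} recently described a martingale route to percolation crossing formulas, and noted that it has versions for $\kappa\in(4,8)$. To our knowledge the law of $J$ has not been derived before for any $\kappa$.

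\begin{remark}\label{rem:perc}
Let $\kappa=6$. The even terms of the series in (1) with $2\cos\chi=n=1$ add up to $q^{1/24}\prod(1-q^m)$. The ratio of $Z_1$ to this sum is the polychromatic two-arm formula of~\cite{SXZ}. The ratio for general $u$ is the CLE$_6$ form of Cardy's prediction~\cite{Car02} for $2j$ alternating crossings, which \cite[Section 1.3]{SXZ} lists as beyond the reach of its method. All our statements are about CLE, and we do not carry out the passage to lattice models.
\end{remark}

\subsection{Overview of the proof}\label{sec:overview}

Theorem~\ref{thm:indep} follows the strategy of~\cite{ARS22}, based on Liouville quantum gravity (LQG). We view the annulus inside a whole-plane CLE on a quantum sphere, where it can be explored from either side. This identifies its field, and the reweighting method of~\cite{AHS} then relates the modulus to the conformal radius. Combined with~\eqref{eq:known}, this gives everything except the dependence on $u$.

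The law of $J$ needs a different idea. In the half-plane, the loops that cross between two boundary rays form a renewal process of i.i.d.\ conformal maps. The composition of $j$ such maps has an attracting fixed point. Linearizing it glues the two ends of the explored region into an annulus with $j$ crossings, and the modulus is determined by the multiplier. A cyclic permutation of the maps gives the same annulus. We show that this symmetry yields a resampling property that characterizes the crossings of CLE. The use of resampling to characterize a law is in the spirit of~\cite{GMQ}. Given $J\ge1$ and modulus $\tau$, the probability that $J=j$ is then proportional to $p_j(\pi/\tau)/j$, where $p_j$ is the $j$-step density of an explicit random walk.

\subsection{Outlook and perspectives}\label{sec:outlook}

\begin{itemize}
\item The full formula of~\cite{DJS} has two more parameters, which reweight the contractible loops touching only one boundary. CLE has infinitely many such loops, so these parameters call for a different continuum model. We do not treat them.
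\item We do not know the probability that $\cL$ touches a prescribed proper arc of $\partial\D$.
\item The gluing in Section~\ref{sec:close} also makes sense for nested loops, where it produces a torus. It may be useful for wrapping probabilities.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

We use probabilistic language for infinite measures. To \emph{sample from the counting measure} on a random countable set means to sum over its elements inside the expectation. The letter $C$ denotes positive constants that depend only on $\kappa$.

\subsection{CLE and its exploration}

Here and in Section~\ref{sec:renewal}, CLE means non-nested CLE$_\kappa$. Each loop is oriented so that the region it surrounds is on its left. A \emph{Dobrushin ensemble} in $\Omega$ from $z$ to $z'$ consists of a chordal SLE$_\kappa$ from $z$ to $z'$ and independent CLEs in the components to its right. The boundary arc to its right is the \emph{free arc}.

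Let $I$ be a boundary arc running clockwise from $z$ to $z'$, and let $\eta^I$ be the exploration of a CLE along $I$. We use two standard groups of facts. For (E) see \cite[Theorem 5.4]{She09}, whose hypotheses are verified in~\cite{IG}, and \cite[Section 3]{GMQ}. For (A) see \cite[Lemmas 2.3, 2.5 and 2.8]{MWu} and \cite[Appendix A]{GMQ}.

\begin{itemize}
\item[(E)] The curve $\eta^I$ is a chordal SLE$_\kappa(\kappa-6)$ from $z$ to $z'$, with force point on the side of $I$. Each excursion from $I$ follows one loop, from its first point on $I$ to its last. Condition on the past at a stopping time during an excursion. In the component adjacent to $z'$, the rest of the current loop and the undiscovered loops form a Dobrushin ensemble from the tip to the start of the excursion. It is independent of the contents of the other components. Once the loops that were started are completed, the components outside them contain independent CLEs.
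\item[(A)] If two domains agree in a relatively open set containing $I$, then the two laws of $\eta^I$, stopped on leaving a compact subset of that set, are equivalent. With positive probability $\eta^I$ hits a given arc disjoint from $I$, while staying close to a given simple path leading there. With positive probability $\eta^I$ stays in a given neighborhood of the boundary arc to its left, and the same holds for chordal SLE$_\kappa$.
\end{itemize}

\begin{lemma}\label{lem:palm}
(a) In a CLE in $\Omega$, sample $\omega$ from the counting measure on loops that touch $\partial\Omega$. Given $\omega$, the other loops form independent CLEs in the components of $\Omega\setminus\omega$ not surrounded by $\omega$.

(b) In a Dobrushin ensemble from $z$ to $z'$, sample $\omega$ from the counting measure on loops that touch the free arc. Then $z$ and $z'$ lie on the boundary of one component of $\Omega\setminus\omega$, so $\omega$ avoids the other arc. Given $\omega$, this component contains a Dobrushin ensemble from $z$ to $z'$.
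\end{lemma}

\begin{proof}
(a) Fix $z,z'\in\partial\Omega$, and restrict to loops $\omega$ for which $z$ and $z'$ lie in different components of $\partial\Omega\setminus\omega$. Countably many pairs cover all boundary-touching loops. The exploration from $z$ to $z'$ traces $\omega$, and all loops it meets earlier lie in the component $\Omega_z$ of $\Omega\setminus\omega$ adjacent to $z$. By (E), given $\omega$ and the loops in $\Omega_z$, the other components contain independent CLEs. The exploration from $z'$ to $z$ gives the same statement for $\Omega_{z'}$. The two statements together prove (a).

(b) Take a CLE and disjoint boundary arcs $I,I'$, and stop $\eta^I$ when it first hits $I'$. By (E), the component beyond the stopped curve contains a Dobrushin ensemble whose free arc lies in the original boundary. A loop $\omega$ touching this arc is therefore a boundary-touching loop of the CLE. Now reverse the order of conditioning. First condition on $\omega$ using (a). Then run the same exploration in the component that contains its starting point, and apply (E) there. This proves (b) in the domain beyond the stopped curve, and hence in every domain by conformal invariance.
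\end{proof}

We also use whole-plane nested CLE$_\kappa$. Sample a loop from the counting measure on loops surrounding $0$. Given this loop, the complementary component containing $0$ carries a nested CLE. By inversion invariance, so does the component containing $\infty$ \cite[Theorem 1.1 and Section 2.3]{GMQ}.

\subsection{Liouville quantum gravity}

Let $\gamma=4/\sqrt\kappa$ and $Q=\frac\gamma2+\frac2\gamma$. A quantum surface is a domain with a field $\phi$, modulo the coordinate change $\phi\mapsto\phi\circ\psi+Q\log|\psi'|$. Its boundary length is the mass of $e^{\gamma\phi/2}$ on the boundary.

Let $h$ be the centered Gaussian field on $\D$ with covariance $G(z,z')=-\log|z-z'|-\log|1-z\bar z'|$. Let $\LF_\alpha$ be the law of $\phi=h-\alpha\log|\cdot|+c$, where $c$ is sampled from $e^{(\alpha-Q)c}dc$. Put $p=\frac2\gamma(\alpha-Q)$. For $|p|<1$, integrating over $c$ shows that the boundary length has law $C_\alpha a^{p-1}da$ with $0<C_\alpha<\infty$.

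The value $\alpha=\gamma$ corresponds to $p_0=-x_0/\pi\in(-1,0)$. Up to a constant, the law of $(\D,\phi,0)$ under $\LF_\gamma$ is the quantum disk with one bulk point \cite[Theorem 3.4]{ARS21}. We denote it by $\QD=\int\QD(b)\,db$, disintegrated over the boundary length $b$.

Let $Y_b$ satisfy $\E e^{-tY_b}=e^{-bt^\beta}$, let $\rho_b$ be its density, and put $K(b,b')=\int_0^\infty l\rho_b(l)\rho_{b'}(l)\,dl$. By scaling and the formula $\E Y_1^s=\Gamma(1-s/\beta)/\Gamma(1-s)$,
\begin{equation}\label{eq:K}
\int_0^\infty K(b,b')\,b'^{\,p-1}db'=\beta\, b^p\,\E[Y_1^{\beta p}]\,\E[Y_1^{-\beta p}]=b^p\,\frac{\sin\pi\beta p}{\sin\pi p},\qquad |p|<1 .
\end{equation}

\begin{theorem}[\cite{ACSW}]\label{thm:weld}
Draw an independent whole-plane CLE$_\kappa$ on the two-pointed quantum sphere with marked points $0$ and $\infty$. Sample a loop from the counting measure on loops surrounding $0$. The complementary components containing $0$ and $\infty$, viewed as marked quantum surfaces, have joint law
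\[
C\iint K(b,b')\,\QD(b)\times\QD(b')\,db\,db' .
\]
\end{theorem}

This is a marginal of the following results. By \cite[Theorem 1.1]{ACSW}, the loop has the law of the SLE$_\kappa$ loop measure. By the welding theorem in \cite[Section 3]{ACSW}, its two sides are generalized quantum disks with joint law $C\int l\,\mathrm{GQD}_{1,0}(l)\times\mathrm{GQD}_{1,0}(l)\,dl$. A sample from $\mathrm{GQD}_{1,0}$ is a sample from $\QD$ with a forested boundary, and foresting turns length $b$ into generalized length $Y_b$; see also~\cite{AHSY}. Forgetting the forests gives the statement.

\begin{theorem}[{\cite[Theorem 1.5]{ARS22}}]\label{thm:ratio}
Let $\mathcal C_\tau$ be the cylinder of circumference $1$ and height $\tau$. Let $a,b$ be its two boundary lengths under a free-boundary Gaussian free field. Then for $|p|<1$,
\[
\E[(b/a)^p]=\frac{\pi\beta p}{\sin\pi\beta p}\,e^{\pi\beta\tau p^2}.
\]
\end{theorem}

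The reference states this for imaginary $p$, and it extends by analyticity.

\section{The modulus from conformal welding: proof of Theorem~\ref{thm:indep}}\label{sec:mod}

Fix $k$ and an event $E\subset\{\cL_k\cap\partial\D=\emptyset\}$ determined by the annulus ensemble. Sample a field $\phi$ and a nested CLE from $\LF_\gamma\times\bbP$, restricted to $E$. Write $\tau=\tau_k$. Let $\psi:\mathcal C_\tau\to\cA_k$ be conformal, with a uniformly random rotation, and put $\varphi=\phi\circ\psi+Q\log|\psi'|$. Let $a$ and $b$ be the lengths of the outer and inner boundary under $\varphi$, and let $M$ be the law of $(\tau,\varphi)$.

Define $M^*$ in the same way after the inversion $z\mapsto1/z$. Thus under $M^*$ the unit circle is the inner boundary of the annulus and has length $b$. Put $N=a^{-p_0}M^*$.

\begin{lemma}\label{lem:twosided}
Under $\LF_\gamma\times\bbP$ restricted to $E$, the joint law of $(\tau,\varphi)$ and the surface $(D_k,\phi,0)$ is
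\begin{equation}\label{eq:joint}
C\,N(d\tau,d\varphi)\int K(b,b')\,\QD(b')\,db' .
\end{equation}
In particular, $M=Cb^{p_0}N$.
\end{lemma}

\begin{proof}
On the sphere of Theorem~\ref{thm:weld}, sample $(\omega,\omega')$ from the counting measure on pairs of loops surrounding $0$ such that $\omega'$ is the $k$-th one inside $\omega$. Restrict to the event that the ensemble between them satisfies $E$. Consider the annular surface between them and the component of $0$ in the complement of $\omega'$. We compute their joint law in two ways.

First regard $\omega$ as the sampled loop. By Theorem~\ref{thm:weld} and~\eqref{eq:K} with $p=p_0$, its component containing $0$ has law $Ca^{p_0}\QD$. This component carries an independent nested CLE. So the joint law is $Ca^{p_0}$ times the law in the statement.

Next regard $\omega'$ as the sampled loop. Its component containing $\infty$ carries an independent nested CLE, and this decorated surface determines $(\tau,\varphi)$ and $E$. By Theorem~\ref{thm:weld}, the joint law is $CM^*(d\tau,d\varphi)\int K(b,b')\QD(b')\,db'$.

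Comparing the two gives~\eqref{eq:joint}. The last claim follows from~\eqref{eq:K}.
\end{proof}

The next lemma is a Cameron--Martin version of the characterization of the annulus field in~\cite{ARS22}.

\begin{lemma}\label{lem:field}
There is a finite measure $m$ such that $N$ is described as follows. Sample $\tau$ from $m$. Let $\varphi$ modulo constants be a free-boundary Gaussian free field on $\mathcal C_\tau$. Choose the constant so that $a$ has law $da/a$, independently of the rest.
\end{lemma}

\begin{proof}
Call $f$ \emph{admissible} if it is smooth on the closed cylinder, has zero normal derivative, and is harmonic near the boundary. It may depend measurably on $\tau$. Put $(\varphi,f)_\nabla=-\frac1{2\pi}\int\varphi\,\Delta f$. We claim that
\begin{equation}\label{eq:CM}
\text{under $N$, the law of $(\tau,\varphi+f)$ is }\ e^{(\varphi,f)_\nabla-\frac12(f,f)_\nabla}N .
\end{equation}

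Suppose first that $f$ vanishes near the inner boundary. Condition on the CLE and on $\psi$, and extend $\hat f=f\circ\psi^{-1}$ by zero to $\D$. Let $\bar f$ be its mean on $\partial\D$. Shifting $h$ by $\hat f-\bar f$ and $c$ by $\bar f$ shows that the law of $\phi+\hat f$ has density
\[
\exp\big((h,\hat f)_\nabla-\tfrac12(f,f)_\nabla-(\gamma-Q)\bar f\big)=\exp\big((\phi,\hat f)_\nabla-\tfrac12(f,f)_\nabla+Q\bar f\big)
\]
with respect to $\LF_\gamma$. Here we used $(-\log|\cdot|,\hat f)_\nabla=\hat f(0)-\bar f=-\bar f$. On the outer boundary $\partial_n\log|\psi'|=|\psi'|$, so Green's formula gives $(\log|\psi'|,f)_\nabla=\bar f$. Hence $(\phi,\hat f)_\nabla+Q\bar f=(\varphi,f)_\nabla$, and~\eqref{eq:CM} holds for $M$. The shift does not change $b$, so it holds for $N=Cb^{-p_0}M$.

If $f$ vanishes near the outer boundary, the same argument applies to $M^*$, and now $a$ is unchanged. Any admissible $f$ is a sum of one function of each kind, by a cutoff in the height. This proves~\eqref{eq:CM}.

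Taking $f$ constant gives $N=N_0\times da/a$, where $N_0$ is a measure on $\tau$ and fields modulo constants. We have $M[1\le a\le2]<\infty$ and $M^*[1\le b\le2]<\infty$. So both $(b/a)^{p_0}$ and $(a/b)^{p_0}$ are $N_0$-integrable, and therefore $N_0$ is finite. By~\eqref{eq:CM},
\[
N_0\big[g(\tau)\,e^{(\varphi,f)_\nabla-\frac12(f,f)_\nabla}\big]=N_0[g(\tau)]
\]
for all bounded $g$ and admissible $f$. Every test function of mean zero equals $\Delta f$ for some admissible $f$. So the conditional Laplace functional of $\varphi$ given $\tau$ is that of the free field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
Fix $\alpha$ with $|p|<1$. Let $F:\D\to D_k$ be conformal with $F(0)=0$, and let $X$ be the average of $\phi\circ F+Q\log|F'|$ over $\{|z|=\frac12\}$. This is a function of the surface $(D_k,\phi,0)$. We weight both sides of Lemma~\ref{lem:twosided} by $e^{(\alpha-\gamma)X}$, as in~\cite{AHS,ARS21}.

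Given the CLE, we have $X=X_h-\gamma\log(\CR_k/2)+Q\log\CR_k+c$. Here $X_h$ is centered Gaussian with variance $-\log(\CR_k/2)$. Its covariance with $h(z)$ is $G(z,0)$ for $z$ outside $F(\frac12\overline\D)$. By Girsanov's theorem, the weighted field outside this set has law $2^{(\alpha^2-\gamma^2)/2}\CR_k^\lambda\,\LF_\alpha$, where
\[
\lambda=(\alpha-\gamma)Q-\tfrac12(\alpha^2-\gamma^2)=\tfrac\beta2(p_0^2-p^2),\qquad\text{that is,}\qquad x(\lambda)=\pi|p| .
\]
The same computation with $F$ the identity shows that the weighted $\QD$ has boundary length law $2^{(\alpha^2-\gamma^2)/2}C_\alpha b'^{\,p-1}db'$.

Now compare the laws of $(\tau,a)$ on the two sides and cancel the common factor. By~\eqref{eq:K}, Lemma~\ref{lem:field} and Theorem~\ref{thm:ratio}, for every $g\ge0$,
\[
\E[\CR_k^\lambda\,g(\tau_k);E]
=C\,\frac{\sin\pi\beta p}{\sin\pi p}\int g(\tau)\,\frac{\pi\beta p}{\sin\pi\beta p}\,e^{\pi\beta\tau p^2}m(d\tau)
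=C\beta\,\frac{x}{\sin x}\int g(\tau)\,e^{-2\pi\lambda\tau}e^{\pi\beta\tau p_0^2}m(d\tau).
\]
The case $\lambda=0$ identifies $m$ in terms of the law of $\tau_k$ on $E$. Replacing $g$ by $e^{2\pi\lambda\tau}g$, we obtain
\[
\E[(e^{2\pi\tau_k}\CR_k)^\lambda g(\tau_k);E]=r(\lambda)\,\E[g(\tau_k);E]
\]
for $\lambda$ in a neighborhood of $0$. Since $E$ and $g$ are arbitrary, this proves independence. The moment formula extends to $\lambda>\frac\kappa8-1$ because $r$ is analytic there.
\end{proof}

\section{Bridging loops from a renewal process}\label{sec:renewal}

We work on $T^c$ and identify $\cA_1$ with $\bbA_{\tau_1}$, using a uniformly random rotation.

A \emph{strand} is an oriented arc of a loop that starts on the outer boundary, ends on the inner boundary, and avoids both in between. A bridging loop does not surround $0$, so it lifts to a closed non-crossing loop in the universal cover. Hence it has exactly one strand, and $J$ is the number of strands.

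A strand $s$ does not separate the two boundaries, since after doing so its loop would stay on the side of its starting point. Let $\Omega_s$ be the component of its complement that is adjacent to both boundaries. This is a quadrilateral, whose sides are the two circles and the left and right sides of $s$.

Let $\cD_s$ be the law of the Dobrushin ensemble in $\Omega_s$ from the end of $s$ to its start, whose non-free arc is the left side of $s$. Under $\cD_s$, we let $J$ be one plus the number of strands of its loops.

\subsection{Cutting the annulus along a strand}

\begin{proposition}\label{prop:cut}
Sample $s$ from the counting measure on strands. The law of $(\cL,s)$ is $\sigma$-finite. Given $(\cL,s)$, the remainder of the loop containing $s$ and the other loops in $\Omega_s$ have law $\cD_s$.
\end{proposition}

\begin{proof}
Let $\omega$ be the loop containing $s$, and let $\omega'$ be the remainder of $\omega$.

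\textbf{Step 1: The other loops.} Apply Lemma~\ref{lem:palm}(a) first to $\omega$ and then to $\cL$, which touches $\omega$. Given $(\omega,\cL)$, the other loops form independent CLEs in the components outside both.

For a CLE in a quadrilateral, consider the probability that no loop touches two given opposite sides. It is positive by (A). It increases with their extremal distance, as one sees by shrinking the sides. Let $c(s)$ be this probability for $\Omega_s$ and the two circles. At most one component outside $\omega$ is adjacent to both circles, and it lies in $\Omega_s$. So $\bbP[J=1\mid\omega,\cL]\ge c(s)$, which gives
\begin{equation}\label{eq:dom}
\E\sum_s c(s)\le1 .
\end{equation}
This proves $\sigma$-finiteness. It remains to show that $\omega'$ is an SLE$_\kappa$ in $\Omega_s$.

\textbf{Step 2: Exploring along a fixed arc.} Let $I\subset\partial\D$ be an arc, and let $\sigma$ be the first time that $\eta^I$ hits $\cL$. Fix a capacity time $t$, and suppose that $\sigma<t$ and that both times lie in the same excursion. Then $\cL$ either lies in a component that has been cut off, or is a loop of the Dobrushin ensemble in (E) that touches its free arc. In the second case we apply Lemma~\ref{lem:palm}(b). In both cases, given $\eta^I[0,t]$ and $\cL$, the rest of the current loop is an SLE$_\kappa$ in the complement of these two sets.

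Let $t$ decrease to $\sigma$ through dyadic approximations. The hull of $\eta^I[\sigma,t]$ shrinks to a point, so the same description holds at time $\sigma$. The loop keeps $\cL$ on its right, so it continues from the left side of its tip.

\textbf{Step 3: Shrinking the arc.} For a dyadic arc $I$ of generation $m$, let $G_I$ be the event that $\sigma<\infty$ and that the current excursion of $\eta^I$, up to time $\sigma$, is a strand. Call this strand $s_I$. The event is determined by $\eta^I[0,\sigma]$ and $\cL$, and different arcs of generation $m$ give different strands.

Conversely, let $s$ be a strand starting at $z$, and let $I$ be the dyadic arc containing $z$. The point $z$ is an endpoint of a component of $\partial\D\setminus\omega$, and for large $m$ the arc $I$ begins in this component. The part of $\eta^I$ before $z$ then consists of other loops that touch $I$ before $z$. By Lemma~\ref{lem:palm}(a), these belong to a CLE in one component of $\D\setminus\omega$. That CLE is locally finite and has no loop through $z$, so this part of $\eta^I$ shrinks to $z$ as $m\to\infty$.

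Hence $s=s_I$ for all large $m$, and the domain in Step 2 is $\Omega_s$ minus a hull that shrinks to a corner. The images of $\omega'$ under the uniformizing maps of these domains therefore converge to its image under the uniformizing map of $\Omega_s$. Test Step 2 against a bounded continuous function of this image, times a function of $(\cL,s_I)$ bounded by $c(s_I)$. Sum over $I$ and let $m\to\infty$. By~\eqref{eq:dom} and dominated convergence, the claim follows.
\end{proof}

\subsection{A uniqueness lemma}

Fix $\tau$, and consider curves $s$ that cross $\bbA_\tau$ and for which $\Omega_s$ exists. Define the sub-probability kernel
\[
\mathsf P(s,\cdot)=\cD_s\Big[\frac1J\sum_{s'}\delta_{s'}\Big],
\]
where $s'$ runs over the strands of the loops in $\Omega_s$. A $\sigma$-finite measure $\nu$ on such curves is \emph{balanced} if $\nu(ds)\mathsf P(s,ds')$ is symmetric in $(s,s')$.

\begin{lemma}\label{lem:unique}
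Any two nonzero balanced measures are proportional.
\end{lemma}

\begin{proof}
Let $\nu_1,\nu_2$ be balanced, and put $\nu=\nu_1+\nu_2$ and $f=d\nu_1/d\nu$. By symmetry, $f(s)=f(s')$ for $\nu(ds)\mathsf P(s,ds')$-a.e.\ pair. Also, $\mathsf P(s,\cdot)$ gives no mass to a fixed $\nu$-null set, for $\nu$-a.e.\ $s$. Removing null sets countably many times, we find a set $\mathcal G$ of full measure with the following property. For $s\in\mathcal G$, $\mathsf P(s,\cdot)$-a.e.\ $s'$ lies in $\mathcal G$ and has $f(s')=f(s)$.

A \emph{corridor} is a closed Jordan subdomain $U$ of $\overline{\bbA_\tau}$ bounded by an arc of each circle and two disjoint smooth crossing arcs. Explore a CLE in $U$ along a small arc in the middle of its outer side. Restrict to the event that the exploration hits the inner circle before coming within a fixed small distance of the two crossing arcs. Let $\Lambda_U$ be the law of the strand found at that time. By (A), $\Lambda_U\ne0$.

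If $s\cap U=\emptyset$, then $\Lambda_U\ll\mathsf P(s,\cdot)$. Indeed, the SLE of $\cD_s$ avoids $U$ with positive probability. On that event $U$ lies in the closure of a component that carries a CLE, and the first part of (A) applies.

Call $U$ \emph{good} if some $s\in\mathcal G$ avoids it. Then $\Lambda_U$-a.e.\ strand lies in $\mathcal G$ and has $f=f(s)$. So this value depends only on $U$; call it $f_U$. If $U'$ is disjoint from a good $U$, then a $\Lambda_U$-typical strand avoids $U'$. Hence $U'$ is good and $f_{U'}=f_U$.

Any two corridors are joined by a finite chain of corridors in which consecutive ones are disjoint. To see this, pass to thin corridors and join them by an isotopy in which the ends slide along the circles. Two nearby corridors in the isotopy are both disjoint from a third one. Finally, every $s\in\mathcal G$ avoids some corridor. So $f$ is constant on $\mathcal G$.
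\end{proof}

\subsection{A renewal process in the half-plane}

Consider a Dobrushin ensemble in $\bbH$ from $1$ to $-1$. Its free arc contains $I_-=(-\infty,-1)$ and $I_+=(1,\infty)$. Let $s_1,s_2,\dots$ be the strands of its loops from $I_-$ to $I_+$, ordered towards $\infty$. They avoid $[-1,1]$ by Lemma~\ref{lem:palm}(b). Let $F_j$ map $\bbH$ conformally onto the unbounded component of $\bbH\setminus s_j$, fixing $\infty$ and sending $\pm1$ to the endpoints of $s_j$. Define $L_j$ by $F_j(z)\sim e^{L_j}z$ as $z\to\infty$, and let $F_0$ be the identity.

\begin{lemma}\label{lem:step}
The curves $t_j=F_{j-1}^{-1}(s_j)$ are i.i.d. Each $L_j$ has a density $p_j$, and for $u\in[0,1]$ and a.e.\ $L>0$,
\begin{equation}\label{eq:trace}
\sum_{j\ge1}\frac{u^j}j\,L\,p_j(L)=e^{\theta^2L/(4\beta)}\,Z_u(\pi/L).
\end{equation}
\end{lemma}

\begin{proof}
Follow the SLE until it hits $I_-$, and then explore the remaining loops along $I_-$. By (E) and the coordinate change in~\cite{SW}, this is one SLE$_\kappa(\kappa-6)$ from $1$ to $\infty$ with force point $-1$. It completes $s_j$ at its first visit to $I_+$ after it has returned to $I_-$ following $s_{j-1}$. By (E), the unbounded component then contains a new Dobrushin ensemble. So the $t_j$ are i.i.d.

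Let $W$ be the driving function. Let $V\le W\le X$, where $V$ and $X$ are the images of the leftmost and rightmost real points of the hull together with $[-1,1]$. Then
\[
dW=\sqrt\kappa\,dB+\frac{\kappa-6}{W-V}\,dt,\qquad dV=\frac{2\,dt}{V-W},\qquad dX=\frac{2\,dt}{X-W}.
\]
Put $U=\frac{W-V}{X-V}$, and use $v=\log\frac{X-V}2$ as time. By It\^o's formula,
\[
dU=\sqrt{\tfrac\kappa2U(1-U)}\,d\tilde B+\beta^{-1}\big(2\theta(1-U)-\beta U\big)\,dv,\qquad U_0=1 .
\]
The curve visits $I_-$ when $U=0$ and $I_+$ when $U=1$. So $L_1$ is the time that $U$ takes to go from $1$ to $0$ and back.

For $\zeta<0$, let $\xi=\sqrt{\theta^2+4\beta\zeta}$ and $a_\pm=(\theta\pm\xi)/2$. The process $e^{\zeta v}\,{}_2F_1(a_+,a_-;2\theta;U_v)$ is a bounded martingale until $U$ hits $1$. The process $e^{\zeta v}\,{}_2F_1(a_+,a_-;\beta;1-U_v)$ is a bounded martingale until $U$ hits $0$. By optional stopping, Gauss's summation formula and the reflection formula,
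\[
\E e^{\zeta L_1}=\frac{\Gamma(2\theta-a_+)\Gamma(2\theta-a_-)}{\Gamma(2\theta)\Gamma(\theta)}\cdot
\frac{\Gamma(\beta-a_+)\Gamma(\beta-a_-)}{\Gamma(\beta)\Gamma(1-2\theta)}
=\frac{\cos\pi\theta-\cos3\pi\theta}{\cos\pi\xi-\cos3\pi\theta}.
\]
By~\eqref{eq:delta}, it follows that
\[
\sum_{j\ge1}\frac{u^j}j\,\E[L_je^{\zeta L_j}]=-\partial_\zeta\log\big(1-u\,\E e^{\zeta L_1}\big)
=-\partial_\zeta\log\frac{\cos\pi\xi-\cos\pi\delta}{\cos\pi\xi-\cos3\pi\theta}.
\]
As a function of $\zeta$, the numerator is entire of order $\frac12$. Its zeros are $\zeta(\delta+2m)$ for $m\in\Z$, where $\zeta(\xi)=(\xi^2-\theta^2)/(4\beta)$. The same holds for the denominator with $3\theta$ in place of $\delta$. By Hadamard factorization, the last display equals
\[
\sum_{m\in\Z}\Big(\frac1{\zeta(\delta+2m)-\zeta}-\frac1{\zeta(3\theta+2m)-\zeta}\Big).
\]
For $\zeta<-\theta^2/(4\beta)$, this is the Laplace transform of the right side of~\eqref{eq:trace}. Uniqueness of Laplace transforms gives both the existence of the densities and~\eqref{eq:trace}.
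\end{proof}

\subsection{Closing up the renewal process}\label{sec:close}

Fix $j$ and write $F=F_j$, $L=L_j$. By reflection, $F$ extends to a univalent map from $\hat{\mathbb C}\setminus[-1,1]$ onto a proper subset of itself, with attracting fixed point $\infty$. By Koenigs's theorem \cite[Section 8]{Mil}, the limit $\Xi=\lim_{m}e^{-mL}F^{\circ m}$ is univalent on this domain. It satisfies $\Xi\circ F=e^L\Xi$ and $\Xi(z)\sim z$ at $\infty$. Up to a constant factor, it is the only such solution with a simple pole at $\infty$.

The map $\Xi$ sends $\bbH$ into $\bbH$ and $I_\pm$ into $\mathbb R_\pm$. The sets $e^{mL}\Xi(\bbH)$ decrease in $m\in\Z$, with union $\bbH$ and empty intersection. So the sets $e^{mL}\Xi(\bbH\setminus F(\bbH))$ partition $\bbH$. Let $\vartheta$ be an independent uniform angle, and put
\[
\Pi_j(z)=e^{i\vartheta}\exp\Big(-\frac{2\pi i}{L}\big(\log\Xi(z)-i\pi\big)\Big),\qquad \tau=\frac\pi L .
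\]
Then $\Pi_j\circ F=\Pi_j$, and $\Pi_j$ is a bijection from $\bbH\setminus F(\bbH)$ onto $\bbA_\tau$. It sends $I_-$ to the outer circle and $I_+$ to the inner circle.

Disintegrate the measure $\sum_j\bbP[(L_j,\Pi_j(s_j))\in\cdot\,]$ as $\int\mu_L\,dL$. Thus $\mu_L$ is a measure on curves crossing $\bbA_{\pi/L}$.

\begin{proposition}\label{prop:close}
For a.e.\ $L$, the measure $\mu_L$ is balanced, and $\int\mu_L(ds)\,\cD_s[J=j]=p_j(L)$ for all $j\ge1$.
\end{proposition}

\begin{proof}
Sample $j$ from the counting measure, and let $\Omega$ be the component of $\bbH\setminus s_j$ adjacent to $[-1,1]$. The rest of the loop containing $s_j$ lies on the other side of $s_j$. So by Lemma~\ref{lem:palm}(b), given $s_j$, the domain $\Omega$ contains a Dobrushin ensemble from $1$ to $-1$. Its strands are $s_1,\dots,s_{j-1}$.

The map $\Pi_j$ depends only on $s_j$ and $\vartheta$. Put $s=\Pi_j(s_j)$. The identity $\Pi_j\circ F=\Pi_j$ glues $[-1,1]$ to the left side of $s_j$. Hence $\Pi_j$ maps $\Omega$ conformally onto $\Omega_s$, and takes $[-1,1]$ to the left side of $s$. So given $(L,s)$, the curves $\Pi_j(s_1),\dots,\Pi_j(s_{j-1})$ are the strands of a sample from $\cD_s$. This proves the second claim. It also shows that $\mu_L(ds)\,\mathsf P(s,ds')\,dL$ equals
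\begin{equation}\label{eq:pairs}
\sum_j\frac1j\sum_{i<j}\bbP\big[L_j\in dL,\ \Pi_j(s_j)\in ds,\ \Pi_j(s_i)\in ds'\big].
\end{equation}

Let $g_i=F_{i-1}^{-1}\circ F_i$, which is a function of $t_i$. Then $F=g_1\circ\dots\circ g_j$ and $s_i=g_1\circ\dots\circ g_{i-1}(t_i)$. Replace $(t_1,\dots,t_j)$ by $(t_2,\dots,t_j,t_1)$, which has the same law, and mark the new objects with a tilde. We have $\tilde F=g_1^{-1}\circ F\circ g_1$. So $\tilde L=L$, and $\tilde\Xi$ is a positive multiple of $\Xi\circ g_1$. Thus $\tilde\Pi_j=\Pi_j\circ g_1$ up to a rotation, which is absorbed by $\vartheta$.

Moreover, $g_1(\tilde s_i)=s_{i+1}$ for $i<j$, and $g_1(\tilde s_j)=F(s_1)$. Since $\Pi_j\circ F=\Pi_j$, the law of $(L_j;\Pi_j(s_1),\dots,\Pi_j(s_j))$ is invariant under cyclic shifts of the curves. Shifting by $i$ turns the pair of indices $(j,i)$ into $(j-i,j)$. So~\eqref{eq:pairs} is symmetric in $(s,s')$.
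\end{proof}

\section{Derivation of the formulas}\label{sec:final}

In this section $x=iy$ with $y>0$, so that $\lambda=\beta(x_0^2+y^2)/(2\pi^2)$.

\begin{lemma}\label{lem:invert}
Let $H$ be a bounded function of the annulus ensemble of $\cA_k$. Suppose that for large $y$,
\[
\frac2n\sinh y\;\E[\CR_k^\lambda H]=\sum_{\xi\ge0}c_\xi e^{-\xi y},
\]
with absolute convergence. Then $\E[H;\tau_k\in d\tau]=w(\tau)\sum c_\xi\br\xi\,d\tau$. Conversely, this density formula implies the first identity whenever the series converges absolutely.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:indep}, $\E[e^{-2\pi\lambda\tau_k}H]=\frac{x_0}{\sin x_0}\frac{\sinh y}y\,\E[\CR_k^\lambda H]$. On the other hand,
\[
\int_0^\infty\tau^{-1/2}\br\xi\, e^{-\beta\tau y^2/\pi}d\tau=\frac{\pi e^{-\xi y}}{\sqrt\beta\,y},
\qquad\text{so}\qquad
\int_0^\infty e^{-2\pi\lambda\tau}w(\tau)\br\xi\,d\tau=\frac n2\,\frac{x_0}{\sin x_0}\,\frac{e^{-\xi y}}y .
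\]
Now use uniqueness of Laplace transforms.
\end{proof}

The same proof applies to sums over $k$ whose transforms converge absolutely. We will also use
\begin{equation}\label{eq:images}
\sum_{m\in\Z}e^{-|d+2m|y}=\frac{\cosh(1-d)y}{\sinh y},\qquad 0\le d\le2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:annulus}(1) and (3)]
The successive steps of nested CLE are i.i.d. So by~\eqref{eq:known}, for $k\ge2$,
\[
\E[\CR_k^\lambda;1_{T_1}=i,1_{T_k}=i']=\Phi_i\Phi_{i'}S^{k-2}.
\]
After multiplication by $\sinh y$ this is $O(e^{-(2\beta-1)y})$, so only $\xi>0$ occur. Lemma~\ref{lem:invert} gives (3).

For (1), put $\ell=2\cos\chi$. The term $k=1$ has transform $BS$, and the term $k\ge2$ has transform $S^k$. Using $\sinh y-\sinh(1-2\theta)y=2\cosh\beta y\sinh\theta y$, we get
\[
\frac2n\sinh y\Big(BS+\sum_{k\ge2}(\ell/n)^{k-1}S^k\Big)=\frac{2\sinh y}{2\cosh\beta y-\ell}-2\sinh\theta y
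=\sum_{m\in\Z}\frac{\sin(m+1)\chi}{\sin\chi}\,e^{-|\beta m-\theta|y}.
\]
The last step uses $(2\cosh\beta y-\ell)^{-1}=\sum_{m\ge1}\frac{\sin m\chi}{\sin\chi}e^{-m\beta y}$. Lemma~\ref{lem:invert} gives (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:annulus}(2) and Theorem~\ref{thm:J}]
\textbf{Step 1: The case $u=1$.} On $T^c$, let $\widetilde D$ be the component of $0$ after the boundary-touching loops are removed. By \cite[Theorem 1.3, Proposition 2.2 and Lemma 2.3]{ASYZ}, its conformal radius has moments $B$ on $T^c$, and given $\widetilde D$ the loops inside it form a CLE. By local finiteness, $J\ge1$ exactly when $\cL$ touches $\partial\widetilde D$. Hence
\[
\E[\CR_1^\lambda;T^c,J\ge1]=BA,\qquad\E[\CR_1^\lambda;T^c,J=0]=B^2S .
\]
We have $\frac2n\sinh y\;BA=\big(\cosh(1-\theta)y-\cosh(1-3\theta)y\big)/\sinh y$ and $\delta(1)=\theta$. So Lemma~\ref{lem:invert} and~\eqref{eq:images} give
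\begin{equation}\label{eq:total}
\bbP[J\ge1,\tau_1\in d\tau]=w(\tau)Z_1(\tau)\,d\tau .
\end{equation}

\textbf{Step 2: General $u$.} Let $\nu_\tau$ be the conditional intensity of strands given $\tau_1=\tau$. By Proposition~\ref{prop:cut}, $\nu_\tau(ds)\mathsf P(s,ds')$ is the conditional intensity of ordered pairs of distinct strands, weighted by $1/J$. So $\nu_\tau$ is balanced, and
\[
\int\nu_\tau(ds)\,\cD_s[J=j]=j\,\bbP[J=j\mid\tau_1=\tau].
\]
By~\eqref{eq:total} and~\eqref{eq:trace}, both $\nu_\tau$ and $\mu_{\pi/\tau}$ are nonzero for a.e.\ $\tau$ with $Z_1(\tau)>0$, and the remaining $\tau$ carry no mass on $\{J\ge1\}$. By Proposition~\ref{prop:close} and Lemma~\ref{lem:unique}, the two measures are proportional. Therefore $\bbP[J=j\mid J\ge1,\tau_1=\tau]$ is proportional to $p_j(\pi/\tau)/j$. By~\eqref{eq:trace},
\[
\E[u^J\mid J\ge1,\tau_1=\tau]=Z_u(\tau)/Z_1(\tau).
\]
Together with~\eqref{eq:total}, this proves Theorem~\ref{thm:annulus}(2).

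Lemma~\ref{lem:invert} and~\eqref{eq:images} now give~\eqref{eq:J} for $x=iy$. Both sides of~\eqref{eq:J} are analytic for $\operatorname{Re}\lambda>\frac\kappa8-1$, the left side because it is dominated by $BA$ at $\operatorname{Re}\lambda$. This proves Theorem~\ref{thm:J}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DJS}]
Put $c_i=\ell_i-\cos\chi=\sin\chi\cot v_i$ and $K_0=\cosh\beta y$. Define
\[
E_i=c_i\sinh\theta y+\cos\chi\cosh\theta y\tanh\beta y,\qquad P_i=c_i\sinh\theta y+\sqrt{-1}\,\sin\chi\cosh\theta y .
\]
Then $(\ell_iA+\ell BS)/n=E_i/\sinh y$. By Theorem~\ref{thm:J} and a geometric sum over $k$, the quantity $\frac2n\sinh y\sum_{k\text{ odd}}\E[\CR_k^\lambda W_k]$ equals
\[
\frac{\sinh(1-2\theta)y}{K_0}+\frac{\cosh(1-\delta)y-K_0}{\sinh y}+\frac{K_0E_1E_2}{(K_0^2-\cos^2\chi)\sinh y}.
\]
In the series of the corollary, replace $\br\xi$ by $e^{-|\xi|y}$ and sum the geometric series. The result is
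\[
\frac{\cosh(1-\delta)y}{\sinh y}+\frac1{\sin\chi\sinh y}\operatorname{Im}\frac{P_1P_2}{\sinh(\beta y-\sqrt{-1}\,\chi)} .
\]
Expanding the imaginary part and using $\sinh y\,\sinh(1-2\theta)y=K_0^2-\cosh^2\theta y$ shows that the two expressions agree. Lemma~\ref{lem:invert} completes the proof.
\end{proof}

\end{document}
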